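\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\defn}{\doteq}
\newcommand{\e}{\mathrm{e}}
\newcommand{\im}{\mathrm{i}}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ord}{\mathrm{O}}
\newcommand{\pa}{\phi_{\mathrm{a}}}
\newcommand{\pb}{\phi_{\mathrm{b}}}
\newcommand{\va}{v_{\mathrm{a}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}
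\DeclareMathOperator{\diag}{diag}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\newcommand{\step}[1]{\par\smallskip\noindent\textit{#1.}\ }
\allowdisplaybreaks

\begin{document}

\title{Finite-Time Breakdown of the Time-Dependent Kohn--Sham Equation for the Homogeneous Electron Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the inverse problem of time-dependent density functional theory, which asks for a potential under which non-interacting electrons follow a prescribed density.
We show that in three dimensions it need not be solvable globally in time, even for the constant density on the torus, which is a ground-state density of the Coulomb gas.
For every number $N\ge2$ of electrons there are smooth Slater determinants, arbitrarily close in $L^2$ to the Fermi sea, whose Kohn--Sham potential is smooth and unique before a time $T$ and diverges at one point like $(T-t)^{-1}$.
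The singularity is modelled on a self-similar solution, which we turn into an exact periodic solution by solving a retarded equation for the potential, starting at the singular time.
Finally, the same construction gives smooth Schr\"odinger maps of finite energy from $\RR^3$ to $\CC\mathrm{P}^3$ which blow up in finite time.
\end{abstract}

%----------------------------------------------------------------------------%

\section{Introduction}

The purpose of this paper is to show that a solution of the \textbf{time-dependent Kohn--Sham equation} (in units where the kinetic energy is $-\Delta$)
\begin{equation}\label{eq:KS}
  \im\partial_t\phi_l=-\Delta\phi_l+v\phi_l,
  \qquad
  \sum_{l=1}^N\abs{\phi_l}^2=\rho
\end{equation}
on the torus $\TT^3=\RR^3/(2\pi\ZZ)^3$ can cease to exist after a finite time, although $\rho$ stays smooth and strictly positive.
Here the density $\rho(t,x)$ and the initial values of the orthonormal orbitals $\phi_l$ are given, while the real potential $v(t,x)$ is unknown.
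Time-dependent density functional theory rests on the solvability of \eqref{eq:KS} when $\rho$ is the density of an interacting system; this is the time-dependent \textbf{$v$-representability problem}.
Lauritsen, Lewin and Oldenburg recently proved existence and uniqueness of the potential on the torus for data which are analytic in space \cite{llo:letter,llo:torus}, and then developed a theory in Sobolev spaces \cite{llo:sobolev}.
As far as we know, it has remained open whether the potential persists for as long as the density is smooth and positive.
We answer this question in the negative, with $\rho$ constant in space and time (theorem~\ref{thm:main} and corollary~\ref{cor:electrons}).
A general existence theory for smooth solutions in three dimensions is therefore necessarily local in time.
Our initial states are specially prepared: they can be taken close to the non-interacting ground state in $L^2$, but we do not control their energy.

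The uniqueness of the potential goes back to Runge and Gross \cite{runge:1984}, and its construction as a power series in time to van Leeuwen \cite{leeuwen:1999}.
A fixed-point scheme meant to work on a whole time interval was proposed by Ruggenthaler and van Leeuwen \cite{ruggenthaler:2011}; the assumptions behind these arguments are examined in \cite{ruggenthaler:2015,fournais:2016}.
For a single scalar orbital, \eqref{eq:KS} reduces to an elliptic equation for the phase, and no singularity forms while $\rho$ is smooth and positive.
Breakdown is known on lattices, where the current through a bond is bounded in terms of the density \cite{baer:2008,li:2008}, see also \cite{duez:2026}.
This obstruction is absent in the continuum.

\subsection{The homogeneous electron gas}

The Hamiltonian of $N$ electrons on $\TT^3$, with periodic Coulomb repulsion and no external potential, has compact resolvent and commutes with translations.
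Its lowest eigenspace thus contains a joint eigenvector of the translations.
This stationary state has the density $\rho=N/(2\pi)^3$ at all times.
Hence the density which we prescribe is that of an interacting ground state.
Since the external and Hartree potentials are constant, $v$ is then the exact exchange-correlation potential, up to a function of time.

\subsection{Kohn--Sham orbitals}

We collect all scalar components of all orbitals in one vector $\phi\in\CC^M$ and divide by $\sqrt\rho$.
Thus $M=2N$ for general spin orbitals, $M=N$ for spin-polarized electrons, and $M=N/2$ for doubly occupied orbitals.
The equation becomes
\begin{equation}\label{eq:main}
  \im\partial_t\phi=-\Delta\phi+v\phi,
  \qquad
  \abs\phi=1 .
\end{equation}
For $M=2$ this is the incompressible Schr\"odinger flow of \cite{chern:2016}, whose local theory in two dimensions is given in \cite{kim:2026}.
We shall take $M\ge4$ and work on $X=\TT^3$ and $X=\RR^3$ at the same time.

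We write $(a,b)\defn\sum_l\bar a_lb_l$ and denote the first basis vector by $e_1$.
For a set $\Omega$ of finite measure we put
\[
  \gamma_\Omega(\phi)\defn\frac1{\abs\Omega}\int_\Omega\phi\,\phi^*\,\dif x .
\]
The matrix $\gamma(\phi)\defn\gamma_{\TT^3}(\phi)$ contains the scalar products of the components and is conserved.
Equation \eqref{eq:main} is invariant under the \textbf{gauge transformations} $(\phi,v)\mapsto(\e^{-\im\alpha}\phi,v+\dot\alpha)$, where $\alpha(t)$ is real and $\alpha(0)=0$, and under the \textbf{time reversal} $(\phi,v)(t)\mapsto(\bar\phi,v)(T-t)$.

\subsection{The equation for the potential}

Define the current and the kinetic stress by
\[
  j(\phi)\defn2\Im(\phi,\nabla\phi),
  \qquad
  S_{ab}(\phi)\defn\Re(\partial_a\phi,\partial_b\phi).
\]
Every solution of the linear Schr\"odinger equation with real potential $v$ satisfies
\begin{equation}\label{eq:continuity}
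  \partial_t\abs\phi^2=-\dv j=2\Im(\Delta\phi,\phi),
  \qquad
  \partial_tj=\nabla\Delta\abs\phi^2-4\dv S-2\abs\phi^2\nabla v ,
\end{equation}
and hence the \textbf{force balance equation} \cite{leeuwen:1999}
\begin{equation}\label{eq:force}
  (\partial_t^2+\Delta^2)\abs\phi^2=4\dv\dv S+2\dv\big(\abs\phi^2\nabla v\big).
\end{equation}
Once the density is prescribed, this ties the classical field $v$ to the expectation value $S$.

Pinamonti and Siemssen \cite{pinamonti:2015} solved another problem of this kind, the cosmological semiclassical Einstein equation.
They expand the quantum modes in a Dyson series, so that the expectation value becomes a retarded functional of the classical field alone.
The resulting Volterra equation is solved by Banach's fixed-point theorem, and the solution is continued for as long as it obeys certain bounds.
We shall treat \eqref{eq:force} by their method, with two changes.
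First, we reverse time and start at the singularity.
Data at a singularity were used in \cite{pinamonti:2011} for the Big Bang and in \cite{merle:1990} for the nonlinear Schr\"odinger equation.
Second, since $S$ loses one derivative, we impose the constraint only on a band of frequencies and remove the cutoff by an energy estimate.

In section~\ref{sec:profile} we construct the singularity, a self-similar solution on $\RR^3$ which is smooth for $t\ge0$ except at $(t,x)=(0,0)$.
In section~\ref{sec:approximate} we insert it into a solution of the linear Schr\"odinger equation whose density equals $1$ to infinite order at $t=0$.
The remaining error is removed in section~\ref{sec:exact} by the Volterra argument.
Section~\ref{sec:maximal} contains the main results and section~\ref{sec:final} some comments.
The standard results which we use are stated in the appendix.

%----------------------------------------------------------------------------%

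\section{Self-similar solutions}
\label{sec:profile}

We shall match a concentrated static solution at the origin to a small perturbation of the singular static solution $(0,x/\abs x)$.
Self-similar solutions which accumulate at a singular static one are known for the harmonic map flow and for wave maps \cite{fan:1999,bizon:2000}, and were obtained by matching for the nonlinear heat equation in \cite{collot:2019}.
Those profiles are real.
Ours is complex and, as for the nonlinear Schr\"odinger equation \cite{bahri:2021}, a frequency $\mu$ has to be adjusted to remove a rapidly oscillating tail.

\subsection{Reduction}

A curve $b$ in the unit sphere of $\CC^k$ is called \textbf{horizontal} if $(b,b')=0$.
For $M=4$, $t>0$ and $\mu\in\RR$ we make the ansatz
\begin{equation}\label{eq:ansatz}
  \phi=\Big(t^{\im\mu}Z_0(y),\ Z_1(y)\frac{x}{\abs x}\Big),
  \qquad
  v=\frac{V(y)}t,
  \qquad
  y\defn\frac{\abs x}{\sqrt t},
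\end{equation}
where $Z=(Z_0,Z_1)$ is a horizontal curve in the unit sphere of $\CC^2$.
Then \eqref{eq:main} reads
\begin{equation}\label{eq:Z}
  Z''+\Big(\frac2y-\frac{\im y}2\Big)Z'-\diag\Big(\mu,\frac2{y^2}\Big)Z=VZ .
\end{equation}
It suffices that the left-hand side be a complex multiple of $Z$.
Indeed, the scalar product with $Z$ then gives the real factor
\begin{equation}\label{eq:V}
  V=-\abs{Z'}^2-\mu\abs{Z_0}^2-2y^{-2}\abs{Z_1}^2 .
\end{equation}
In terms of $W\defn Z_0/Z_1$, horizontality means
\begin{equation}\label{eq:lift}
  \frac{Z_1'}{Z_1}=-\frac{\overline WW'}{1+\abs W^2},
\end{equation}
and the condition on the left-hand side of \eqref{eq:Z} becomes
\begin{equation}\label{eq:W}
  W''+\Big(\frac2y-\frac{\im y}2\Big)W'+\Big(\frac2{y^2}-\mu\Big)W=\frac{2\overline W\,W'^2}{1+\abs W^2}.
\end{equation}
The function $1/W$ satisfies the same equation with the sign of $2y^{-2}-\mu$ reversed.
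Thus \eqref{eq:W} is, for $y>0$, a regular equation for a curve in the Riemann sphere.
Every such curve has a horizontal lift $Z$, which is unique up to a constant phase.

Let
\[
  \nu\defn\frac{\sqrt7}2,
  \qquad
  \beta_\pm\defn-\frac12\pm\im\nu,
  \qquad
  a_\pm\defn\frac{\beta_\pm}2-\im\mu,
  \qquad
  \mu\in I\defn\Big[0,\frac\nu2\Big].
\]
The $\beta_\pm$ are the roots of $\beta^2+\beta+2$.
Factoring out $y^{\beta_\pm}$ and passing to the variable $\im y^2/4$ turns the linear part of \eqref{eq:W} into Kummer's equation.
The linear part therefore has the solutions
\begin{equation}\label{eq:basis}
  W_\pm(y)\defn y^{\beta_\pm}\,{}_1F_1\big(a_\pm;1\pm\im\nu;\im y^2/4\big),
  \qquad
  W_+W_-'-W_+'W_-=-2\im\nu\,y^{-2}\e^{\im y^2/4}.
\end{equation}
The \textbf{coordinates} of a function $W$ at $y$ are the numbers $c_\pm$ for which $(W,W')=\sum_\pm c_\pm(W_\pm,W_\pm')$ at that point.

\subsection{Solutions at infinity}

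Put $W=\zeta\,y^{2\im\mu}h(\tau)$ with $\tau\defn y^{-2}$, $\zeta\in\CC$ and $\varepsilon\defn\abs\zeta^2$.
Then \eqref{eq:W} holds if
\begin{equation}\label{eq:h}
  4\tau^2h''+\big(\im+(2-8\im\mu)\tau\big)h'+(2+2\im\mu-4\mu^2)h
  =\frac{8\varepsilon\,\bar h\,(\im\mu h-\tau h')^2}{1+\varepsilon\abs h^2}.
\end{equation}
Since $\tau=t/\abs x^2$, smoothness of $h$ at $\tau=0$ will give smoothness of $\phi$ at $t=0$ for $x\ne0$.

\begin{lemma}\label{lem:outer}
  There is $\tau_0>0$ such that, for all $(\varepsilon,\mu)\in[0,1]\times I$, equation \eqref{eq:h} has a solution $h\in C^\infty[0,\tau_0]$ with $h(0)=1$, and $(h,h')(\tau_0)$ is continuous in $(\varepsilon,\mu)$.
\end{lemma}
\begin{proof}
  The equation has the form $4\tau^2h''+\im h'=A(h)+\tau B(\tau,h,h')$, where $A$ and $B$ are smooth, in the real sense, in their arguments and in the parameters.
  For a formal series $\sum h_n\tau^n$, its coefficient of $\tau^n$ determines $h_{n+1}$ from $h_0,\dots,h_n$.
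  Hence there is a formal solution with $h_0=1$, whose coefficients are smooth in the parameters.

  With $q\defn h'+\im A(h)$ the equation is equivalent to a system
  \[
    h'=q-\im A(h),
    \qquad
    4\tau^2q'+\im q=\tau\tilde B(\tau,h,q)
  \]
  with smooth $\tilde B$.
  For $\xi\defn(h,q)$ we write it as
  \begin{equation}\label{eq:xi}
    \xi'=-\frac{\im}{4\tau^2}\diag(0,1)\,\xi+\frac1\tau\,\mathcal N(\tau,\xi),
  \end{equation}
  where $\mathcal N$ is smooth.
  Borel's lemma gives a function $\xi_0$, smooth in $(\tau,\varepsilon,\mu)$, for which the right-hand side minus the left-hand side is a function $g=\Ord(\tau^\infty)$, together with its derivatives and uniformly in the parameters.
  The first term on the right of \eqref{eq:xi} has a unitary propagator $\mathcal U$, and we look for $\delta=\xi-\xi_0$ as a solution of
  \[
    \delta(\tau)=\int_0^\tau\mathcal U(\tau,\tau')\Big(\frac{\mathcal N(\tau',\xi_0+\delta)-\mathcal N(\tau',\xi_0)}{\tau'}+g(\tau')\Big)\,\dif\tau' .
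  \]
  Let $L$ be a Lipschitz constant of $\mathcal N$ for $\tau\le1$ and $\abs{\xi-\xi_0}\le1$.
  On functions with $\abs\delta\le1$, the right-hand side has Lipschitz constant $L/p$ in the norm $\sup\tau^{-p}\abs{\delta(\tau)}$.
  Fix $p_0>2L$ and choose $\tau_0\le1$ such that $\int_0^\tau\abs g\le\tau^{p_0}/2$ for $\tau\le\tau_0$.
  We obtain a contraction of the set $\{\abs\delta\le\tau^{p_0}\}$, whose fixed point is continuous in the parameters.
  The iterates starting from $0$ are bounded in each of the norms with $p\ge p_0$, so $\delta=\Ord(\tau^\infty)$.
  Repeated differentiation of the equation for $\delta$ gives the same bound for all its derivatives.
\end{proof}

Let $y_0\defn\tau_0^{-1/2}$, and let $d_\pm(\varepsilon,\mu)$ be the coordinates of $y^{2\im\mu}h(y^{-2})$ at $y_0$.
They are continuous functions of $(\varepsilon,\mu)$.

\begin{lemma}\label{lem:sign}
  The numbers $d_\pm(0,\mu)$ do not vanish.
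  Moreover, $\abs{d_-(0,\mu)/d_+(0,\mu)}$ is larger than $1$ for $\mu=0$ and smaller than $1$ for $\mu=\nu/2$.
\end{lemma}
\begin{proof}
  For $\varepsilon=0$, both $y^{2\im\mu}h(y^{-2})$ and $(\im/4)^{a_+}y^{\beta_+}U(a_+,1+\im\nu,\im y^2/4)$ solve the linear part of \eqref{eq:W}; here $U$ is Tricomi's function.
  Both have the form $y^{2\im\mu}k(y)$ with $k\to1$ and $k'=\Ord(y^{-3})$ at infinity, the second one by \eqref{eq:U-infinity} and Cauchy's estimate.
  Their Wronskian is thus $\Ord(y^{-3})$.
  By \eqref{eq:basis} it vanishes, and the two functions coincide.
  The connection formula \eqref{eq:U-connection} now gives
  \[
    d_\pm(0,\mu)=\Big(\frac\im4\Big)^{a_\pm}\frac{\Gamma(\mp\im\nu)}{\Gamma(a_\mp)}\ne0,
    \qquad
    \abs*{\frac{d_-(0,\mu)}{d_+(0,\mu)}}^2=\e^{\pi\nu}\abs*{\frac{\Gamma(a_-)}{\Gamma(a_+)}}^2 .
  \]
  For $\mu=0$ we have $a_-=\bar a_+$, and the last expression equals $\e^{\pi\nu}>1$.
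  For $\mu=\nu/2$ we have $a_+=-\frac14$ and $a_-=-\frac14-\im\nu$.
  Since $4<\pi\nu<5$, formula \eqref{eq:gamma} yields
  \[
    \abs*{\frac{\Gamma(a_+)}{\Gamma(a_-)}}^2
    =\prod_{k\ge0}\Big(1+\frac{\nu^2}{(k-\frac14)^2}\Big)
    \ge(1+16\nu^2)\prod_{k\ge1}\Big(1+\frac{\nu^2}{k^2}\Big)
    =29\,\frac{\sinh\pi\nu}{\pi\nu}>\e^{\pi\nu}.
    \qedhere
  \]
\end{proof}

\subsection{Solutions at the origin}

Let $\lambda>0$ and $s\defn y/\lambda$, and put $1/W=s\,f(s)$.
Then \eqref{eq:W} becomes
\begin{equation}\label{eq:f}
  f''+\frac4sf'=\lambda^2\Big(\frac\im2(f+sf')-\mu f\Big)+\frac{2\bar f\,(f+sf')^2}{1+s^2\abs f^2}.
\end{equation}
Denote the right-hand side by $G$.
The integral equation
\[
  f'(s)=s^{-4}\int_0^s s'^4\,G\,\dif s',
  \qquad f(0)=1,
\]
is a contraction in $C^1$ on a short interval.
Its solution is continuous in $(\lambda,\mu)\in[0,1]\times I$, where we now allow $\lambda=0$.
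As a radial function on a ball in $\RR^5$, it solves $\Delta f=G$ with $G$ a smooth function of $\abs x^2$, $f$ and $x\cdot\nabla f$.
By elliptic regularity, $f$ is a smooth even function of $s$.
We denote by $W^\lambda$ the maximal continuation of this solution of \eqref{eq:W} in the Riemann sphere.

\begin{lemma}\label{lem:inner}
  For small $\lambda>0$ and $\mu\in I$, the solution $W^\lambda$ exists on $(0,y_0]$ and is finite at $y_0$.
  Its coordinates $c_\pm(\lambda,\mu)$ at $y_0$ are continuous and
  \[
    \lim_{\lambda\to0}\lambda^{\beta_\pm}c_\pm(\lambda,\mu)=C_\pm
    \quad\text{uniformly in }\mu\in I,
  \]
  where $C_-=\overline{C_+}\ne0$ does not depend on $\mu$.
\end{lemma}
\begin{proof}
  On $(0,y_0]$ we have $\abs{W_\pm}+y\abs{W_\pm'}\le Cy^{-1/2}$, uniformly in $\mu$.
  The right-hand side of \eqref{eq:W} is bounded by $2\abs W\abs{W'}^2$.
  By variation of constants and \eqref{eq:basis}, the coordinates $c(y)=(c_+,c_-)$ of a non-zero solution satisfy
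  \begin{equation}\label{eq:c}
    \abs{c'}\le K\abs c^3y^{-2},
    \qquad\text{hence}\qquad
    \abs[\big]{(\abs c^{-2})'}\le2Ky^{-2},
  \end{equation}
  with $K$ independent of $\mu$ and of the solution.

  \step{The static solution}
  For $\lambda=0$ the function $f$ is real, and $sf=\tan\theta$ leads to $s^2\theta''+2s\theta'=\sin2\theta$.
  In the variable $\ln s$ this is a damped pendulum.
  Its energy $\frac12(s\theta')^2-\sin^2\theta$ tends to $0$ as $s\to0$ and is strictly decreasing.
  Therefore $\theta$ exists for all $s$, stays in $(0,\pi)$ and approaches the only equilibrium in this interval: $\theta\to\pi/2$ and $s\theta'\to0$ as $s\to\infty$.

  For large $s$, let $C(s)=(C_+(s),C_-(s))$ be the coordinates of $\cot\theta$ with respect to the functions $s^{\beta_\pm}$.
  They are complex conjugates of each other and do not vanish.
  They satisfy \eqref{eq:c} in the variable $s$, after enlarging $K$ if necessary, and $\abs{C(s)}^2/s\to0$.
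  Thus $\abs{C(s_1)}^{-2}>2K/s_1$ for large $s_1$, while $\abs C^{-2}$ varies by at most $2K/s_1$ on $[s_1,\infty)$.
  It follows that $\abs C$ is bounded above and away from zero there.
  Then $C'$ is integrable, and $C_\pm(s)$ has a non-zero limit $C_\pm$.

  \step{Small $\lambda$}
  Fix a large $s_1$.
  As $\lambda\to0$, continuous dependence shows that $W^\lambda(\lambda s)$ exists up to $s_1$ and converges to $\cot\theta$ in $C^1$ near $s_1$.
  Also $\lambda^{-\beta_\pm}W_\pm(\lambda s)\to s^{\beta_\pm}$ in $C^1$ near $s_1$.
  Hence the coordinates of $W^\lambda$ satisfy
  \[
    \lambda^{\beta_\pm}c_\pm(\lambda s_1)\to C_\pm(s_1)
  \]
  uniformly in $\mu$.
  By \eqref{eq:c}, $\lambda\abs c^{-2}$ varies by at most $2K/s_1$ on $[\lambda s_1,y_0]$, for as long as $W^\lambda$ exists and is finite.
  For large $s_1$ and small $\lambda$ we conclude that $\abs c\le K_1\lambda^{1/2}$, with $K_1$ independent of $s_1$ and $\lambda$.
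  In particular the solution reaches $y_0$.
  The first inequality in \eqref{eq:c} then gives
  \[
    \lambda^{-1/2}\abs{c(y_0)-c(\lambda s_1)}\le KK_1^3/s_1 .
  \]
  It remains to let first $\lambda\to0$ and then $s_1\to\infty$.
\end{proof}

\subsection{Matching}

\begin{proposition}\label{prop:profile}
  For $M=4$ there is a solution $(\phi_\star,v_\star)$ of \eqref{eq:main} which is smooth on $([0,\infty)\times\RR^3)\setminus\{(0,0)\}$ and has the following properties.
  \begin{enumerate}
    \item[a)] $\phi_\star=\big(b_0(t,\abs x),\,b_1(t,\abs x)\,x/\abs x\big)$, where $r\mapsto(b_0,b_1)(t,r)$ is horizontal for each $t\ge0$.
    \item[b)] $v_\star=t^{-1}V_\star(\abs x/\sqrt t)$ with $V_\star(0)<0$, and $t\abs{\nabla\phi_\star(t,0)}^2$ is a positive constant.
    \item[c)] For all $k,l\ge0$,
    \[
      \abs{\partial_t^l\nabla^k\phi_\star}+(t+\abs x^2)\abs{\partial_t^l\nabla^kv_\star}\le C_{kl}\,(t+\abs x^2)^{-l-k/2}.
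    \]
  \end{enumerate}
\end{proposition}
\begin{proof}
  The solution $W^\lambda$ continues as $\zeta y^{2\im\mu}h(y^{-2})$ for $y\ge y_0$ if
  \begin{equation}\label{eq:match}
    \zeta\,d_\pm(\abs\zeta^2,\mu)=c_\pm(\lambda,\mu).
  \end{equation}
  By lemma~\ref{lem:sign} there are continuous logarithms $\ell_\pm(\mu)$ of $d_\pm(0,\mu)/C_\pm$ on $I$.
  Since $\abs{C_+}=\abs{C_-}$, the function $\Re(\ell_+-\ell_-)$ is negative at $\mu=0$ and positive at $\mu=\nu/2$.
  Fix $L>\max\abs{\ell_\pm}$.
  For a large integer $n$ and $(\Re z,\Im z,\vartheta,\mu)$ in the box $[-L,L]^3\times I$, put
  \[
    \lambda\defn\e^{-(2\pi n+\vartheta)/\nu},
    \qquad
    \zeta\defn\lambda^{1/2}\e^z .
  \]
  Then $\lambda^{-\beta_\pm}=\lambda^{1/2}\e^{\pm\im\vartheta}$.
  By lemmas \ref{lem:outer} and~\ref{lem:inner}, the quotient of the two sides of \eqref{eq:match} is $\exp E_\pm$, where $E_\pm$ is continuous and
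  \[
    E_\pm=z+\ell_\pm(\mu)\mp\im\vartheta+\mathrm o(1)
  \]
  uniformly on the box as $n\to\infty$.
  For large $n$, the four functions
  \[
    \Re(E_++E_-),\quad\Im(E_++E_-),\quad\Im(E_--E_+),\quad\Re(E_+-E_-)
  \]
  are negative on the lower and positive on the upper face belonging to $\Re z$, $\Im z$, $\vartheta$ and $\mu$, respectively.
  By the Poincar\'e--Miranda theorem they have a common zero, which solves \eqref{eq:match}.

  Let $Z$ be a horizontal lift of the resulting solution on $(0,\infty)$.
  Near $y=0$ the quotient $Z_1/Z_0$ is smooth and odd, with derivative $1/\lambda$ at $0$.
  By \eqref{eq:lift} with the two components interchanged, $Z_0$ is smooth and even.
  Hence \eqref{eq:ansatz} is smooth for $t>0$, and $t\abs{\nabla\phi(t,0)}^2=3\lambda^{-2}$.
  Moreover, $V(0)=-3\lambda^{-2}-\mu$ by \eqref{eq:V}.

  For $y\ge y_0$, equation \eqref{eq:lift} shows that $yZ_1'/Z_1$ is a smooth function of $\tau\in[0,\tau_0]$.
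  Its value at $\tau=0$ is $2\im\kappa$, where $\kappa\defn-\mu\varepsilon/(1+\varepsilon)$.
  Therefore $y^{-2\im\kappa}Z_1$ and $y^{-2\im(\mu+\kappa)}Z_0$ are smooth functions of $\tau\in[0,\tau_0]$.
  We set
  \[
    \phi_\star\defn t^{\im\kappa}\phi,
    \qquad
    V_\star\defn V-\kappa .
  \]
  This is again a solution, and $V_\star(0)<0$ because $\mu+\kappa\ge0$.
  Since $ty^2=\abs x^2$, the function $\phi_\star$ is smooth up to $t=0$ for $x\ne0$, and so is $v_\star=(\phi_\star,\im\partial_t\phi_\star+\Delta\phi_\star)$.
  Finally, under $(t,x)\mapsto(a^2t,ax)$ the function $\phi_\star$ is multiplied by a constant unitary matrix and $v_\star$ by $a^{-2}$.
  Thus c) follows from smoothness on the compact set $\{t\ge0,\ t+\abs x^2=1\}$.
\end{proof}

For $M>4$ we regard $\phi_\star$ as $\CC^M$-valued by appending zeros.

%----------------------------------------------------------------------------%

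\section{Approximate solutions}
\label{sec:approximate}

By \eqref{eq:force} the potential depends non-locally on the orbitals.
An arbitrary cutoff of $\phi_\star$ would therefore disturb the singularity.
In radial symmetry, however, the constraint just says that the current vanishes, which is a local condition.
For this reason we assemble the data from radial pieces.

\subsection{Data at the singular time}

\begin{definition}
  A \textbf{regular bubble} on the ball $\abs{x-x_0}\le r_1$ is a function $b(\abs{x-x_0})$, where $b$ is a smooth horizontal curve in the unit sphere of $\CC^M$ which is constant near $0$ and equal to $e_1$ near $r_1$.

  A \textbf{singular bubble} on the ball $\abs x\le r_1$ is a function $(b_0(\abs x),b_1(\abs x)x/\abs x,0,\dots,0)$ which agrees with $\phi_\star(0,x)$ near $x=0$, where $b=(b_0,b_1)$ is a smooth horizontal curve on $(0,r_1]$ equal to $(1,0)$ near $r_1$.

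  A \textbf{configuration} is a function which consists of finitely many bubbles on disjoint closed balls and equals $e_1$ elsewhere.
  It is called singular if one of its bubbles is singular, and regular otherwise.
\end{definition}

If $a$ and $b$ are orthonormal, the arc $a\cos\theta+b\sin\theta$ is horizontal.
Every unit vector in $\CC^k$, $k\ge2$, lies on such an arc with $a\in\CC e_1$.
It can thus be joined horizontally to $b$, and then to $e_1$.
The path is smooth if it is parametrized so as to rest at the junctions.
Consequently, singular bubbles exist on arbitrarily small balls.
Furthermore, a regular bubble can take any prescribed unit vector as its value outside an arbitrarily thin boundary layer.

\begin{lemma}\label{lem:data}
  Let $\phi^0\in C(\TT^3;\CC^M)$ have linearly independent components and satisfy $\abs{\phi^0}=1$.
  Then there are singular configurations $\varphi$ with $\gamma(\varphi)=\gamma(\phi^0)$ which are arbitrarily close to $\phi^0$ in $L^2$.
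\end{lemma}
\begin{proof}
  An open subset of $\TT^3$ can be filled, up to arbitrarily small measure, by finitely many disjoint small balls.
  Hence every continuous unit vector field on it is an $L^2$-limit of regular configurations.

  Let $\mathcal C$ be the set of the matrices $\gamma_Q(\varphi)$ of all regular configurations inside a cube $Q$.
  By scaling, it does not depend on $Q$.
  We claim that it contains every positive definite matrix of trace one.
  Its closure contains $aa^*$ for every unit vector $a$.
  Its convex hull is therefore dense in the non-negative matrices of trace one and, being convex, contains the positive definite ones.
  A positive definite matrix remains so after a small multiple of $e_1e_1^*$ is subtracted.
  If it has trace one, it can thus be written as a finite sum
  \[
    \sum_lp_l\gamma_l+\Big(1-\sum_lp_l\Big)e_1e_1^*,
    \qquad
    \gamma_l\in\mathcal C,\quad p_l>0,\quad\sum_lp_l<1 .
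  \]
  Divide $Q$ into small congruent cubes and fill a fraction $p_l'\ge p_l$ of them with a configuration belonging to $\gamma_l$.
  Then shrink these bubbles about their centres by the factor $(p_l/p_l')^{1/3}$.
  This produces the given matrix and proves the claim.

  Choose $M$ points different from $0$ at which the values of $\phi^0$ are linearly independent.
  Let $\Omega\not\ni0$ be a union of small disjoint closed cubes around them, so that $\gamma_\Omega(\phi^0)$ is positive definite.
  On $\TT^3\setminus\Omega$ take a configuration $\varphi$ with a small singular bubble which is so close to $\phi^0$ that
  \[
    \gamma_\Omega(\phi^0)+\frac1{\abs\Omega}\int_{\TT^3\setminus\Omega}\big(\phi^0\phi^{0*}-\varphi\varphi^*\big)\,\dif x
  \]
  is still positive definite.
  This matrix has trace one, so it lies in $\mathcal C$.
  We fill each cube of $\Omega$ with a configuration belonging to it.
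  Then $\gamma(\varphi)=\gamma(\phi^0)$, and $\Omega$ contributes at most $2\abs\Omega^{1/2}$ to the $L^2$-distance.
\end{proof}

\subsection{Expansion in time}

A smooth function $g$ on $(0,1]\times X$ will be called \textbf{flat} if $\norm{\partial_t^lg(t)}_{H^k}=\Ord(t^\infty)$ for all $k$ and $l$.

\begin{lemma}\label{lem:formal}
  For every singular configuration $\varphi$ on $X$ there are functions $\pb$ and $\va$, with $\va$ real, which are smooth on $([0,1]\times X)\setminus\{(0,0)\}$ and have the following properties.
  \begin{enumerate}
    \item[a)] $\pb(0)=\varphi$, and $(\pb,\va)=(e_1,0)$ outside the balls of $\varphi$.
    \item[b)] In a fixed neighbourhood of $x=0$, the pair $(\pb,\va)$ is a gauge transform of $(\phi_\star,v_\star)$ with $\alpha\in C^\infty[0,1]$.
    \item[c)] The functions $E\defn\im\partial_t\pb+\Delta\pb-\va\pb$, $1-\abs{\pb}^2$ and $j(\pb)$ are flat.
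  \end{enumerate}
\end{lemma}
\begin{proof}
  We treat each ball separately and keep the form of its bubble, with $b$ now depending on $t$.
  The Schr\"odinger equation becomes
  \begin{equation}\label{eq:radial}
    \im\partial_tb=-\partial_r^2b-\frac2r\partial_rb+Ab+vb,
    \qquad0<r\le r_1,
  \end{equation}
  with $A=0$ for a regular bubble and $A=\diag(0,2r^{-2})$ for the singular one.
  The current is radial, with component $\jmath=2\Im(b,\partial_rb)$.
  Equation \eqref{eq:radial} implies
  \begin{equation}\label{eq:radial-laws}
    \partial_t\abs b^2=-\partial_r\jmath-\frac2r\jmath,
    \qquad
    \partial_t\jmath=\mathcal S(b)-2\abs b^2\partial_rv,
  \end{equation}
  where $\mathcal S(b)$ is a real expression in $r$, $b$ and the $r$-derivatives of $b$.
  At $t=0$ we have $\abs b=1$ and $\jmath=0$.

  We solve \eqref{eq:radial} together with $2\abs b^2\partial_rv=\mathcal S(b)$ and $v(t,r_1)=0$ in formal power series in $t$.
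  If $b$ is known to order $t^k$, the last two conditions determine $v$ to order $t^k$, and \eqref{eq:radial} then determines $b$ to order $t^{k+1}$.
  All coefficients are smooth on $(0,r_1]$.
  By \eqref{eq:radial-laws}, the series satisfy $\jmath=0$ and $\abs b^2=1$.

  The same recursion shows that, on any subinterval, a formal solution with $\jmath=0$ is determined by its value at $t=0$, up to a formal gauge transformation.
  Near $r_1$ our series is therefore the constant solution $(e_1,0)$.
  On an interval $(0,r_0)$ it is a formal gauge transform of the Taylor series of an exact solution with vanishing current, namely a constant or $(\phi_\star,v_\star)$.
  By Borel's lemma we realize the formal gauge function by a smooth real function, and the series for $(b,v)$ by smooth functions on $[0,1]\times[r_0/2,r_1]$.
  We join the latter to the two exact solutions by a partition of unity in $r$.
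  On the overlaps all Taylor series at $t=0$ agree.
  The three functions in c) thus vanish near the centre and the boundary of the ball, and vanish to infinite order at $t=0$ elsewhere.
\end{proof}

\subsection{Dyson series}

The natural length at time $t$ is $\sqrt t$.
We therefore put
\[
  D\defn\sqrt t\,\nabla,
  \qquad
  \norm g_k^2\defn\sum_{l=0}^k\norm{D^lg}_{L^2}^2,
\]
where $D^lg$ is the array of all ordered derivatives of order $l$.
Proposition~\ref{prop:profile} and lemma~\ref{lem:formal} give
\begin{equation}\label{eq:background}
  \norm{D^k\pb}_{L^\infty}+t\norm{D^k\va}_{L^\infty}\le C_k,
  \qquad
  t\norm{\nabla\va}_{L^3}\le C .
\end{equation}
In addition, every space-time derivative of $\pb$ and $\va$ is bounded by a power of $1/t$.

\begin{proposition}\label{prop:linear}
  There are flat functions $\eta$ and $R$, with $R$ real, such that $\pa\defn\pb+\eta$ satisfies
  \[
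    \im\partial_t\pa=-\Delta\pa+\va\pa,
    \qquad
    \abs{\pa}^2=1-\Delta R .
  \]
  In particular, \eqref{eq:background} also holds for $\pa$.
\end{proposition}
\begin{proof}
  The first equation holds if
  \[
    \eta(t)=\im\int_0^t\e^{\im(t-t')\Delta}E(t')\,\dif t'+(\mathcal K\eta)(t),
    \qquad
    (\mathcal K\eta)(t)\defn-\im\int_0^t\e^{\im(t-t')\Delta}(\va\eta)(t')\,\dif t' .
  \]
  The norm $\norm\cdot_k$ at time $t$ is at most $(t/t')^{k/2}$ times that at time $t'\le t$.
  By \eqref{eq:background}, the operator $\mathcal K$ thus has norm at most $C_k/(p-k/2)$ with respect to $\sup_tt^{-p}\norm{\eta(t)}_k$, for $p>k/2$.
  Since $E$ is flat, the Dyson series for $\eta$ converges in this norm for every $k$ and all large $p$.
  The equation then bounds the time derivatives, so $\eta$ is flat.

  Now $1-\abs{\pa}^2$ is flat, and its time derivative is $\dv j(\pa)$.
  We have
  \[
    j(\pa)=2\nabla\Im(\pb,\eta)+J,
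    \qquad
    J\defn j(\pb)+\Im(\eta,4\nabla\pb+2\nabla\eta).
  \]
  All derivatives of $J$ are $\Ord(t^\infty)$ in $L^{6/5}$, because $\nabla\pb$ has compact support and the last term is a product of flat functions.
  By \eqref{eq:sobolev}, the function $R\defn\int_0^t\big(2\Im(\pb,\eta)+\Delta^{-1}\dv J\big)\dif t'$ has the required properties.
\end{proof}

%----------------------------------------------------------------------------%

\section{Exact solutions}
\label{sec:exact}

We now look for a solution of \eqref{eq:main} of the form $\phi=\pa+\psi$, $v=\va+u$.
The Schr\"odinger equation becomes
\begin{equation}\label{eq:psi}
  \im\partial_t\psi=-\Delta\psi+\va\psi+u\phi .
\end{equation}
We abbreviate
\[
  \sigma\defn\abs\phi^2-\abs{\pa}^2,
  \qquad
  \Sigma\defn S(\phi)-S(\pa),
  \qquad
  m\defn\abs\phi^2-1=\sigma-\Delta R ,
\]
so that the constraint reads $\sigma=\Delta R$.
Subtracting \eqref{eq:continuity} and \eqref{eq:force} for $\pa$ from those for $\phi$, we find
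\begin{align}
  \partial_t\sigma&=2\Im(\Delta\psi,\phi)+2\Im(\Delta\pa,\psi),\label{eq:sigma1}\\
  (\partial_t^2+\Delta^2)\sigma&=4\dv\dv\Sigma+2\dv\big((1+m)\nabla u+\sigma\nabla\va\big).\label{eq:sigma2}
\end{align}

\subsection{The Volterra equation}

Let $P_n$ be the projection onto the frequencies of modulus in $[1/n,n]$, and let $\mathcal E_n$ be the space of real functions in its range, with the $L^2$-norm.
It is invariant under differentiation and embeds continuously in every $H^k$.
Put $R_n\defn\chi(nt)R$, where $\chi$ is smooth, equal to $0$ on $(-\infty,1]$ and equal to $1$ on $[2,\infty)$.
The functions $R_n$ are flat uniformly in $n$.

For $u\in C([1/n,t'];\mathcal E_n)$, let $\psi[u]$ be the solution of the linear equation \eqref{eq:psi} with $\psi(1/n)=0$.
It is given by a Dyson series and is $C^1$ in time with values in every $H^k$.
It is a retarded functional of $u$, and Gronwall's inequality gives, on bounded sets of potentials,
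\begin{equation}\label{eq:retarded}
  \norm{\psi[u](t)-\psi[\tilde u](t)}_{H^3}\le C_n\int_{1/n}^t\norm{u-\tilde u}_{L^2}\,\dif t'' .
\end{equation}
We impose the truncated constraint
\begin{equation}\label{eq:truncated}
  P_n\sigma=P_n\Delta R_n .
\end{equation}
Both sides and their first time derivatives vanish at $t=1/n$.
Hence \eqref{eq:truncated} is equivalent to the equation obtained by applying $\partial_t^2+\Delta^2$ to it.
By \eqref{eq:sigma2}, this is
\begin{equation}\label{eq:elliptic}
  P_n\dv\big((1+m)\nabla u\big)=P_n\dv F,
  \qquad
  F\defn\tfrac12\nabla(\partial_t^2+\Delta^2)R_n-2\dv\Sigma-\sigma\nabla\va .
\end{equation}

We shall work in the region
\begin{equation}\label{eq:region}
  0<t\le t_0,
  \qquad
  \norm\psi_{H^3}\le t^4 .
\end{equation}
There $\norm\psi_{W^{1,\infty}}\le C$ and, by \eqref{eq:background}, $\norm m_{H^3}\le Ct^{5/2}$.
Since $\dv(m\nabla u)=\Delta(mu)-\dv(u\nabla m)$, inequality \eqref{eq:sobolev} shows that the operator $B_mu\defn P_n\Delta^{-1}\dv(m\nabla u)$ on $\mathcal E_n$ has norm at most $\norm m_{L^\infty}+C\norm{\nabla m}_{L^3}$.
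We fix $t_0\le1$, independently of $n$, such that this sum is at most $1/2$ in \eqref{eq:region}.
Then \eqref{eq:elliptic} can be solved for $u$ and takes the form of a Volterra equation,
\begin{equation}\label{eq:volterra}
  u(t)=f_n\big(t,\psi[u](t)\big),
  \qquad
  f_n(t,\psi)\defn(1+B_m)^{-1}P_n\Delta^{-1}\dv F .
\end{equation}
On the part of \eqref{eq:region} where $t\ge1/n$, the $\mathcal E_n$-valued function $f_n$ is continuous, bounded, and Lipschitz in $\psi\in H^3$.

\subsection{Uniform estimates}

In the next two lemmas, $u$ is a solution of \eqref{eq:volterra} on an interval $[1/n,t']$ on which $\psi=\psi[u]$ satisfies \eqref{eq:region}.
All constants, including those in $\Ord(t^\infty)$, may depend on $k$ but not on $n$ or $t'$.

\begin{lemma}\label{lem:potential}
  We have $t\norm u_{L^\infty}\le C$ and, for every $k\ge0$,
  \begin{equation}\label{eq:potential}
    t\norm u_k\le C\norm\psi_{k+1}+\Ord(t^\infty).
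  \end{equation}
\end{lemma}
\begin{proof}
  The bounds \eqref{eq:background} and the product inequality \eqref{eq:moser} give
  \[
    \norm\sigma_k\le C\norm\psi_k,
    \qquad
    \norm m_k\le C\norm\psi_k+\Ord(t^\infty),
    \qquad
    t\norm\Sigma_k\le C\norm\psi_{k+1}.
  \]
  For $k=0$, the claim follows from \eqref{eq:volterra}, \eqref{eq:sobolev} and \eqref{eq:background}, since
  \[
    \norm u_{L^2}\le C\norm\Sigma_{L^2}+C\norm\sigma_{L^2}\norm{\nabla\va}_{L^3}+\Ord(t^\infty).
  \]
  For $k\ge1$ we apply $D^{k-1}$ to \eqref{eq:elliptic} and test with $D^{k-1}u$, whose entries lie in $\mathcal E_n$.
  As $1+m\ge1/2$, we obtain
  \[
    \tfrac12\,t\norm{D^ku}_{L^2}\le t^{3/2}\norm F_{k-1}+t\norm[\big]{[D^{k-1},m]Du}_{L^2}.
  \]
  The first term on the right is at most $C\norm\psi_{k+1}+\Ord(t^\infty)$.
  The second vanishes for $k=1$ and is at most $Ct\norm{Dm}_{L^\infty}\norm u_1\le Ct\norm u_1$ for $k=2$.
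  This proves \eqref{eq:potential} for $k\le2$.
  Consequently,
  \[
    t\norm u_{L^\infty}\le Ct\norm u_{H^2}\le C\norm u_2\le Ct^3 .
  \]
  For $k\ge3$, inequality \eqref{eq:moser} bounds the commutator term by
  \[
    Ct\norm{Dm}_{L^\infty}\norm u_{k-1}+Ct\norm u_{L^\infty}\norm m_k ,
  \]
  and \eqref{eq:potential} follows by induction.
\end{proof}

Estimate \eqref{eq:potential} loses one derivative.
The constraint allows us to recover it.

\begin{lemma}\label{lem:energy}
  For every $k$ we have $\norm\psi_{H^k}+\norm u_{H^k}=\Ord(t^\infty)$.
\end{lemma}
\begin{proof}
  Fix $k\ge1$ and put $p\defn tu$.
  By lemma~\ref{lem:potential} there is a function $\omega(t)=\Ord(t^\infty)$, independent of $n$, such that $Y\defn\norm\psi_k+\omega$ satisfies
  \[
    \norm p_{k-1}+t\norm{\Delta\partial_tR_n}_{k-1}\le CY .
  \]
  Let $f$ be $p$ or $D\psi$, and let $g$ be $\phi$ or $D\phi$.
  Then
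  \begin{equation}\label{eq:products}
    \norm[\big]{\abs{D^af}\,\abs{D^bg}}_{L^2}\le CY
    \qquad\text{for }a+b\le k-1 .
  \end{equation}
  For the part of $g$ which comes from $\pa$, this follows from \eqref{eq:background}.
  For the part which comes from $\psi$, it follows from \eqref{eq:moser}, because $p$, $\psi$ and $D\psi$ are bounded.

  For $l\le k$, equation \eqref{eq:psi} gives
  \[
    t\frac{\dif}{\dif t}\norm{D^l\psi}_{L^2}^2
    =l\norm{D^l\psi}_{L^2}^2+2\Im\int\big(D^l\psi,\,D^l(t\va\psi+p\phi)\big)\,\dif x .
  \]
  By \eqref{eq:background} and \eqref{eq:products}, every term of the Leibniz expansion contributes $\Ord(Y^2)$, except the one in which $k$ derivatives fall on $p$.
  In that term we integrate by parts once:
  \[
    2\int D^kp\cdot\Im(D^k\psi,\phi)\,\dif x
    =-2\int D^{k-1}p\cdot\Im\big(t\Delta D^{k-1}\psi,\phi\big)\,\dif x+\Ord(Y^2).
  \]
  Next we apply $tD^{k-1}$ to \eqref{eq:sigma1}.
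  Using \eqref{eq:background} and \eqref{eq:products} again, we get
  \[
    \norm[\big]{2\Im\big(t\Delta D^{k-1}\psi,\phi\big)-tD^{k-1}\partial_t\sigma}_{L^2}\le CY .
  \]
  The entries of $D^{k-1}p$ lie in $\mathcal E_n$.
  Therefore \eqref{eq:truncated} yields
  \[
    \int D^{k-1}p\cdot tD^{k-1}\partial_t\sigma\,\dif x
    =\int D^{k-1}p\cdot tD^{k-1}\Delta\partial_tR_n\,\dif x=\Ord(Y^2).
  \]
  Altogether $t\frac{\dif}{\dif t}\norm\psi_k^2\le C(\norm\psi_k^2+\omega^2)$.
  Since $\psi(1/n)=0$, it follows that
  \[
    \norm{\psi(t)}_k^2\le C\int_0^t\Big(\frac t{s}\Big)^{C}\omega(s)^2\,\frac{\dif s}{s}=\Ord(t^\infty).
  \]
  As $k$ is arbitrary and $\norm\cdot_{H^k}\le Ct^{-k/2}\norm\cdot_k$, the claim follows from this and \eqref{eq:potential}.
\end{proof}

\begin{theorem}\label{thm:exact}
  Let $\varphi$ be a singular configuration on $X$.
  There are $t_1>0$ and a smooth solution $(\phi,v)$ of \eqref{eq:main} on $(0,t_1]\times X$ such that, for every $k$,
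  \[
    \norm{\phi-\pb}_{H^k}+\norm{v-\va}_{H^k}=\Ord(t^\infty).
  \]
  In particular, $\norm{\phi(t)-\varphi}_{L^2}\to0$ as $t\to0$.
\end{theorem}
\begin{proof}
  By lemma~\ref{lem:energy} there is $t_1\le t_0$, independent of $n$, such that every solution of \eqref{eq:volterra} in the region \eqref{eq:region} satisfies $\norm\psi_{H^3}\le t^4/2$ for $t\le t_1$.

  \step{Fixed $n$}
  Let $n>1/t_1$.
  Suppose that such a solution is given on $[1/n,t']$ with $t'<t_1$; for $t'=1/n$ we take $u=0$.
  Consider its continuous extensions to $[1/n,t'+\delta]$ with $\norm{u(t)}_{L^2}\le\sup\norm{f_n}_{L^2}$.
  The free evolution is unitary on $H^3$, so $\norm{\psi[u](t)}_{H^3}\le t'^4/2+C_n\delta$ on the new interval.
  For small $\delta$ we thus remain in \eqref{eq:region}, and by \eqref{eq:retarded} the right-hand side of \eqref{eq:volterra} is a contraction on this set of extensions.
  The admissible $\delta$ depends only on $n$.
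  Finitely many applications of Banach's fixed-point theorem therefore give a solution $(\psi_n,u_n)$ on $[1/n,t_1]$.
  We extend it by zero to $t<1/n$.

  \step{The limit}
  By lemma~\ref{lem:energy} and \eqref{eq:psi}, the functions $\psi_n$, $\partial_t\psi_n$ and $u_n$ are $\Ord(t^\infty)$ in every $H^k$, uniformly in $n$.
  Along a subsequence, $\psi_n\to\psi$ locally uniformly with all spatial derivatives, and $u_n\to u$ weakly-$*$ in $L^\infty([0,t_1];H^k)$ for every $k$.
  The limit obeys the same bounds and solves \eqref{eq:psi}.
  By \eqref{eq:truncated}, $\sigma-\Delta R$ is orthogonal to every $\mathcal E_n$.
  On the torus it also has mean zero, by conservation of the $L^2$-norm.
  Hence $\sigma=\Delta R$, that is, $\abs\phi=1$.

  Now $m=0$, and \eqref{eq:sigma2} gives
  \[
    u=\tfrac12(\partial_t^2+\Delta^2)R-2\Delta^{-1}\dv\dv\Sigma-\Delta^{-1}\dv(\sigma\nabla\va),
  \]
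  with the mean removed on the torus.
  Thus $u$ has as many continuous time derivatives with values in $\bigcap_kH^k$ as $\psi$ has.
  By \eqref{eq:psi}, $\psi$ has one more than $u$.
  Both are therefore smooth.
  The last assertion follows from lemma~\ref{lem:formal} by dominated convergence.
\end{proof}

%----------------------------------------------------------------------------%

\section{Maximal solutions}
\label{sec:maximal}

After time reversal, theorem~\ref{thm:exact} gives a solution which runs into a singularity.
We still have to exclude that a different potential does better for the same initial state.
Uniqueness on the torus is a subject of \cite{llo:torus,llo:sobolev}; we include a short proof of the version which we need.

\begin{definition}
  A \textbf{strong solution} of \eqref{eq:main} on $[0,T]\times\TT^3$ is a solution with real $v\in L^\infty([0,T];L^2)$ and $\phi\in L^\infty([0,T];H^2)\cap W^{1,\infty}([0,T];L^2)$.
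\end{definition}

This class admits potentials with Coulomb singularities.

\begin{proposition}\label{prop:unique}
  A smooth solution $(\phi,v)$ and a strong solution $(\tilde\phi,\tilde v)$ on $[0,T]\times\TT^3$ with $\phi(0)=\tilde\phi(0)$ differ by a gauge transformation.
\end{proposition}
\begin{proof}
  After a gauge transformation, $u\defn\tilde v-v$ has mean zero.
  Let $\psi\defn\tilde\phi-\phi$.
  The identities \eqref{eq:continuity} and \eqref{eq:force} hold for strong solutions in the sense of distributions, because their weak forms are continuous in $(\phi,v)\in H^2\times L^2$.
  Both densities equal $1$, so $u=-2\Delta^{-1}\dv\dv(S(\tilde\phi)-S(\phi))$.
  By \eqref{eq:sobolev},
  \[
    \norm u_{L^{3/2}}\le C\big(\norm{\nabla\phi}_{L^6}+\norm{\nabla\tilde\phi}_{L^6}\big)\norm{\nabla\psi}_{L^2}\le C\norm\psi_{H^1}.
  \]
  We pair the equation $\im\partial_t\psi=-\Delta\psi+v\psi+u\tilde\phi$ with $\partial_t\psi$ and with $\psi$.
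  The two constraints give $\Re(\tilde\phi,\partial_t\psi)=-\Re(\psi,\partial_t\phi)$.
  With $K\defn1+\sup\abs v$ we obtain
  \[
    \frac{\dif}{\dif t}\int\big(\abs{\nabla\psi}^2+(v+K)\abs\psi^2\big)\,\dif x
    =\int\Big(\partial_tv\,\abs\psi^2+2u\Re(\psi,\partial_t\phi)+2Ku\Im(\psi,\phi)\Big)\,\dif x .
  \]
  The right-hand side is at most $C\norm\psi_{L^2}^2+C\norm u_{L^{3/2}}\norm\psi_{L^3}\le C\norm\psi_{H^1}^2$.
  Gronwall's inequality gives $\psi=0$, and then $u=0$.
\end{proof}

\begin{theorem}\label{thm:main}
  Let $M\ge4$ and $\epsilon>0$.
  Let $\phi^0\in C(\TT^3;\CC^M)$ have linearly independent components and satisfy $\abs{\phi^0}=1$.
  For every sufficiently small $T>0$ there is a smooth solution $(\phi,v)$ of \eqref{eq:main} on $[0,T)\times\TT^3$ with the following properties.
  \begin{enumerate}
    \item[a)] $\gamma(\phi(t))=\gamma(\phi^0)$ for all $t$, and $\norm{\phi(0)-\phi^0}_{L^2}<\epsilon$.
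    \item[b)] Uniformly on $[0,T)\times[-\pi,\pi]^3$,
    \[
      v(t,x)=\frac1{T-t}\,V_\star\Big(\frac{\abs x}{\sqrt{T-t}}\Big)+\Ord(1),
    \]
    where $V_\star$ is smooth, $V_\star(0)<0$ and $V_\star(y)=\Ord(y^{-2})$ at infinity.
    \item[c)] There is no strong solution on $[0,T]\times\TT^3$ with initial value $\phi(0)$.
  \end{enumerate}
\end{theorem}
\begin{proof}
  Lemma~\ref{lem:data} gives a singular configuration $\varphi$ within $\epsilon/2$ of $\overline{\phi^0}$ and with the same matrix $\gamma$.
  The solution of theorem~\ref{thm:exact} conserves $\gamma$ and tends to $\varphi$ in $L^2$ as $t\to0$.
  For small $T$, its time reversal $(\phi,v)$ therefore satisfies a).
  Part b) holds because $\va-v_\star$ is bounded on $(0,1]\times[-\pi,\pi]^3$; the properties of $V_\star$ are contained in proposition~\ref{prop:profile}.

  By b), the mean of $v(t)$ is bounded, while $\norm{v(t)}_{L^2}\ge c\,(T-t)^{-1/4}$ near $T$ for some $c>0$.
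  Suppose that $(\tilde\phi,\tilde v)$ were a strong solution as in c).
  By proposition~\ref{prop:unique} on each $[0,T']$ with $T'<T$, the difference $\tilde v-v$ would depend on $t$ only.
  This contradicts $\tilde v\in L^\infty([0,T];L^2)$.
\end{proof}

\begin{corollary}\label{cor:electrons}
  Let $N\ge2$ and $\rho=N/(2\pi)^3$.
  Consider a Slater determinant of $N$ plane waves with spin up or down, for instance a non-interacting ground state.
  Every $L^2$-neighbourhood of it contains a smooth Slater determinant for which \eqref{eq:KS} has a smooth solution on some interval $[0,T)$, but no strong solution on $[0,T]$.
  The same holds within the spin-polarized determinants if $N\ge4$, and within the determinants of doubly occupied orbitals if $N\ge8$ is even.
\end{corollary}
\begin{proof}
  In the last two cases we apply theorem~\ref{thm:main} to $\phi^0=M^{-1/2}(\e^{\im k_l\cdot x})_{l\le M}$, with $M=N$ and $M=N/2$, respectively.
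  By a), the orbitals are orthonormal after multiplication by a constant.

  In the first case the orbitals are multiples of $\e^{\im k_l\cdot x}\chi_l$, with $\chi_l\in\{\uparrow,\downarrow\}$ and distinct pairs $(k_l,\chi_l)$.
  Every neighbourhood of the identity in $\mathrm{SU}(2)$ spans the complex $2\times2$ matrices.
  Hence there is a smooth map $G:\TT^3\to\mathrm{SU}(2)$, arbitrarily close to the identity, whose four entries are linearly independent.
  Let $q>\max\abs{k_l-k_{l'}}$ be an integer and multiply all orbitals by $G(qx)$.
  This preserves the density and the orthonormality.
  The $2N$ scalar components are now linearly independent, because different wave vectors $k_l$ lie in different cosets of $q\ZZ^3$.
  We apply theorem~\ref{thm:main} with $M=2N$.
\end{proof}

These initial states have the prescribed density and the prescribed time derivative of the density, since they are initial values of solutions.

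We turn to $X=\RR^3$.
If $\CC\mathrm P^3$ is identified with the orthogonal projections $\Pi$ of rank one in $\CC^4$, the \textbf{Schr\"odinger map equation} reads
\begin{equation}\label{eq:map}
  \im\partial_t\Pi=[\Pi,\Delta\Pi].
\end{equation}
Blow-up of Schr\"odinger maps of finite energy is known from $\RR^2$ to the sphere \cite{merle:2013,perelman:2014}, and self-similar solutions of infinite energy were found in \cite{ding:2009,germain:2010}.
We are not aware of an earlier example on $\RR^3$ with data in all Sobolev spaces.

\begin{theorem}\label{thm:map}
  There are $T>0$ and a smooth solution $\Pi:[0,T)\times\RR^3\to\CC\mathrm P^3$ of \eqref{eq:map} such that $\Pi-e_1e_1^*\in C([0,T);H^k)$ for every $k$, and $(T-t)\abs{\nabla\Pi(t,0)}^2$ has a positive limit as $t\to T$.
\end{theorem}
\begin{proof}
  Apply theorem~\ref{thm:exact} with $M=4$ to a single singular bubble, and reverse time.
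  The potential $\va$ is radial, and $\pb(t,Ox)=\diag(1,O)\pb(t,x)$ for all $O\in\mathrm O(3)$.
  The Dyson series, the fixed-point iteration on radial $u$ and the limit $n\to\infty$ preserve this symmetry.
  Hence $j(\phi)$ is a smooth radial vector field.
  It is divergence-free by \eqref{eq:continuity}, so it vanishes.
  Together with $\abs\phi=1$ this gives $(\phi,\nabla\phi)=0$ and $(\phi,\Delta\phi)=-\abs{\nabla\phi}^2$.
  For $\Pi\defn\phi\phi^*$ we then find
  \[
    [\Pi,\Delta\Pi]=\phi\,(\Delta\phi)^*-(\Delta\phi)\,\phi^*=\im\partial_t\Pi,
    \qquad
    \abs{\nabla\Pi}^2=2\abs{\nabla\phi}^2 .
  \]
  The behaviour at $x=0$ follows from proposition~\ref{prop:profile}~b).
\end{proof}

%----------------------------------------------------------------------------%

\section{Final comments}
\label{sec:final}

We have seen that the exact Kohn--Sham system can break down while the interacting system which it represents rests in its ground state.
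The density gives no sign of the singularity.
Neither does the kinetic energy $\int\abs{\nabla\phi}^2$, which is conserved by \eqref{eq:main}.
At time $T$, three linear combinations of the components acquire a point defect of the form $x/\abs x$, up to a radial phase.
Thus no regularity or positivity assumption on $\rho$, and not even interacting $v$-representability, guarantees a global strong solution for all compatible smooth initial states.

Several questions are not settled by our construction.
The initial states are smooth, but we do not know whether they can be chosen analytic, or whether the singularity is stable.
Closely related is the question whether a smooth external field can cause a breakdown when both the interacting and the Kohn--Sham system start exactly in their ground states.
We have also not excluded a continuation beyond $T$ by weak solutions with more singular potentials.
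Finally, the ansatz \eqref{eq:ansatz} needs four components, so it covers neither $M=2,3$ nor Schr\"odinger maps from $\RR^3$ to the sphere.

%----------------------------------------------------------------------------%

\appendix

\section{Standard results}

\textbf{Borel's lemma} states that every formal series $\sum_nt^ng_n(x)$, with coefficients smooth on a compact box, is the Taylor series at $t=0$ of a function which is smooth in $(t,x)$; see \cite[Theorem 1.2.6]{hormander:1990}.

The \textbf{Poincar\'e--Miranda theorem} \cite{miranda:1940} concerns continuous real functions $g_1,\dots,g_d$ on a box $\prod_l[a_l,b_l]\subset\RR^d$.
If each $g_l$ is negative on the face $x_l=a_l$ and positive on the face $x_l=b_l$, then they have a common zero.

On $\RR^3$ and on $\TT^3$, the Gagliardo--Nirenberg inequalities give the product estimate \cite[Section 13.3]{taylor:2011}
\begin{equation}\label{eq:moser}
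  \norm[\big]{\abs{\nabla^af}\,\abs{\nabla^bg}}_{L^2}
  \le C_{ab}\big(\norm f_{L^\infty}\norm{\nabla^{a+b}g}_{L^2}+\norm g_{L^\infty}\norm{\nabla^{a+b}f}_{L^2}\big).
\end{equation}
It is homogeneous in the number of derivatives, so it holds with $D$ in place of $\nabla$ and the same constant.
The dual Sobolev inequality and the Calder\'on--Zygmund inequality read
\begin{equation}\label{eq:sobolev}
  \norm{\Delta^{-1}\partial_ag}_{L^2}\le C\norm g_{L^{6/5}},
  \qquad
  \norm{\Delta^{-1}\partial_a\partial_bg}_{L^p}\le C_p\norm g_{L^p}\quad(1<p<\infty),
\end{equation}
where on the torus $\Delta^{-1}$ takes values in the functions of mean zero.

For $b\notin\ZZ$, Kummer's equation $zw''+(b-z)w'-aw=0$ has the solution
\begin{equation}\label{eq:U-connection}
  U(a,b,z)=\frac{\Gamma(1-b)}{\Gamma(a-b+1)}\,{}_1F_1(a;b;z)
  +\frac{\Gamma(b-1)}{\Gamma(a)}\,z^{1-b}\,{}_1F_1(a-b+1;2-b;z),
\end{equation}
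which satisfies
\begin{equation}\label{eq:U-infinity}
  z^aU(a,b,z)=1+\Ord(1/z)
  \qquad\text{as }z\to\infty,\ \abs{\arg z}<\pi .
\end{equation}
For real $x\notin\{0,-1,-2,\dots\}$ and real $y$,
\begin{equation}\label{eq:gamma}
  \abs*{\frac{\Gamma(x)}{\Gamma(x+\im y)}}^2=\prod_{k\ge0}\Big(1+\frac{y^2}{(x+k)^2}\Big).
\end{equation}
The last three formulas are 13.2.42, 13.7.3 and 5.8.3 in \cite{nist:2010}.

%----------------------------------------------------------------------------%

\end{document}
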